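\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\BC}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\ot}{\otimes}
\newcommand{\tp}{{\mathsf T}}
\newcommand{\bR}{\mathbf R}
\newcommand{\ur}{\underline{\mathbf R}}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bK}{\mathbf K}
\newcommand{\bV}{\mathbf V}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{im}

\title[Explicit tensors beyond $3m$]{More hay from the haystack: explicit tensors of border rank greater than $3m$ in $\BC^m\ot\BC^m\ot\BC^m$}
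\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Tensor rank, Border rank, Quantum expanders, Operator scaling}

\begin{document}

\begin{abstract}
For all large $m$ we construct, in polynomial time, tensors in $\BC^m\ot\BC^m\ot\BC^m$ of border rank at least $(3+10^{-7})m$, and tensors of rank at least $(4-\epsilon)m$. The main step is a proof that good quantum expanders have border rank beyond the reach of linear flattenings.
\end{abstract}

\maketitle

\section{Introduction}

Almost every three-way tensor is hard to compute, yet no one can point to a very hard one. This is the \emph{hay in a haystack} problem for tensors. All previous lower bounds for explicit tensors in $\BC^m\ot\BC^m\ot\BC^m$ stop at $3m$.

The \emph{rank} $\bR(T)$ of $T\in A\ot B\ot C$ is the least number of terms $a\ot b\ot c$ that sum to $T$. Its \emph{border rank} $\ur(T)$ is the least $r$ such that tensors of rank at most $r$ approximate $T$ arbitrarily well.

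A general tensor in $\BC^m\ot\BC^m\ot\BC^m$ has border rank about $m^2/3$ \cite{Lick}. Alexeev, Forbes and Tsimerman \cite{AFT} gave explicit tensors of rank $3m-O(\log m)$. Landsberg and Micha{\l}ek \cite{LM} gave explicit tensors of border rank at least $2.02m$, and Lovitz \cite{Lov} recently raised this to $3m-11m^{3/4}$. To our knowledge these are the best known bounds. Lovitz also proved that linear flattenings certify at most $2m-1$, and asked for explicit tensors of border rank, or even rank, greater than $3m$ \cite[Question 1]{Lov}. We answer both questions.

\begin{theorem}\label{main}
There is an explicit sequence of tensors $T_m\in\BC^m\ot\BC^m\ot\BC^m$, with integer entries bounded independently of $m$, such that for all sufficiently large $m$,
$$\ur(T_m)\geq (3+10^{-7})m.$$
\end{theorem}

The tensor $T_m$ is a sum of small blocks of signs, one for each path of length two in an expander graph. The blocks have side $O((\log m)^{1/3})$ and are chosen to be pairwise uncorrelated, see \S\ref{explicit}. We have not optimized the constant $10^{-7}$. For rank the gain is much larger:

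\begin{theorem}\label{rankthm}
For each $\epsilon>0$ there is an explicit sequence of tensors $S_m\in\BC^m\ot\BC^m\ot\BC^m$ with $\bR(S_m)\geq(4-\epsilon)m$ for all sufficiently large $m$.
\end{theorem}

Theorem \ref{main} rests on the following bound for expanders in the sense of Definition \ref{expdef}. The number $d$ of slices may be constant.

\begin{theorem}\label{thin}
There is $\lambda_0>0$ such that, for $n\geq1/\lambda_0$ and $d\leq n$, every $\lambda_0$-expander $T\in\BC^d\ot\BC^n\ot\BC^n$ has $\ur(T)\geq(2+1.2\cdot10^{-7})n$.
\end{theorem}

\section{Background}

We write $\|X\|$ for the operator norm of a matrix and $\|X\|_2,\|X\|_4$ for its Schatten norms. Inequalities between Hermitian matrices refer to the positive semidefinite order. We identify $T\in\BC^d\ot\BC^n\ot\BC^n$ with its tuple of slices $(T_1,\dots,T_d)$, so that $a\ot b\ot c$ has slices $a_s\,cb^\tp$. For any tuple we put $T(z)=\sum_sz_sT_s$ and $T^\tp=(T_1^\tp,\dots,T_d^\tp)$.

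\begin{definition}\label{expdef}
Let $\Phi(X)=\sum_sT_sXT_s^*$. We call $T$ a \emph{$\lambda$-expander} if, for all $X$,
$$\Big\|\Phi(X)-\frac{\tr X}{n}I\Big\|_2\leq\lambda\|X\|_2 .$$
\end{definition}

This is the notion of a quantum expander \cite{BST,Has}, without the requirement that the slices be multiples of unitaries. The adjoint of $\Phi$ obeys the same bound, so $T^\tp$ is also a $\lambda$-expander. We will use the consequences
\begin{equation}\label{mix}
\Big|\tr(Y\Phi(X))-\frac{\tr X\tr Y}{n}\Big|\leq\lambda\|X\|_2\|Y\|_2,\qquad
\|\Phi(X)\|_2\leq\frac{|\tr X|}{\sqrt n}+\lambda\|X\|_2 .
\end{equation}
For unit vectors $v,b,c$ we have $|c^*T(v)b|^2\leq c^*\Phi(bb^*)c$. Hence
\begin{equation}\label{slice}
\|T(v)\|^2\leq\lambda+1/n .
\end{equation}

As in \cite{LM,Lov}, the first $m$ or so in our bound comes from the border substitution method \cite{LM17,BL}.

\begin{proposition}\label{subst}
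Let $T\in\BC^m\ot\BC^m\ot\BC^m$, let $r\geq\max(m,\ur(T))$ and let $1\leq d\leq m$. There are orthonormal $z_1,\dots,z_d\in\BC^m$ such that $(T(z_1),\dots,T(z_d))$ has border rank at most $r-(m-d)$.
\end{proposition}

\begin{proof}
Write $T$ as a limit of sums of $r$ rank one tensors. For each sum choose $d$ orthonormal vectors annihilated by the first factors of $m-d$ of its terms. Pass to a subsequence along which these vectors converge.
\end{proof}

\begin{remark}
Dvir \cite{Dvir} was, as far as we know, the first to derive border rank bounds from expansion. He obtained $(2-\epsilon)n$ from dimension expanders. Our proof starts from the Koszul flattening underlying Strassen's equations \cite{Str,LO}. We multiply it on both sides by matrices that depend on the decomposition, which is why the barrier of \cite{Lov} does not apply. We normalize these matrices by a constrained version of Kempf--Ness or operator scaling \cite{KN,GGOW}, and we bound a rank by comparing second and fourth moments. Scaling followed by such a comparison is also how the barrier is proved in \cite{Lov}.
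\end{remark}

\section{Explicit tensors}\label{explicit}

As in \cite{LM,Lov}, a sequence of tensors in $\BC^m\ot\BC^m\ot\BC^m$ is \emph{explicit} if a deterministic algorithm writes down the $m$-th one in time polynomial in $m$. In view of Proposition \ref{subst}, we want a tensor all of whose large spaces of slices are expanders.

\begin{definition}
A tensor $T\in\BC^m\ot\BC^m\ot\BC^m$ is \emph{$\eta$-mixing} if, for all $m\times m$ matrices $G,X,Y$,
$$\Big|\langle T,(G\ot X\ot Y)T\rangle-\frac{\tr G\,\tr X\,\tr Y}{m^2}\Big|\leq\eta\,\|G\|\,\|X\|_2\|Y\|_2 .$$
\end{definition}

\begin{lemma}\label{restrict}
If $T$ is $\eta$-mixing and $z_1,\dots,z_d$ are orthonormal, then the matrices $\sqrt{m/d}\,T(z_s)$ form an $(\eta m/d)$-expander.
\end{lemma}

\begin{proof}
The projection $G=(\sum_sz_sz_s^*)^\tp$ has trace $d$, and
$\langle T,(G\ot X^\tp\ot Y)T\rangle=\sum_s\tr\big(YT(z_s)XT(z_s)^*\big)$.
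\end{proof}

We build mixing tensors in the manner of concatenated codes, finding the small blocks by exhaustive search. For $t,t'\in\{\pm1\}^{b\times b\times b}$ define
\begin{gather*}
\sigma(t)=\max|\langle t,x\ot y\ot z\rangle|,\qquad
\kappa(t,t')=\max|\langle t',(G\ot X\ot Y)t\rangle|,\\
\kappa_0(t)=\max|\langle t,(G\ot X\ot Y)t\rangle-\tr G\tr X\tr Y|.
\end{gather*}
The maxima are over unit vectors $x,y,z$, and over $b\times b$ matrices with $\|G\|,\|X\|_2,\|Y\|_2\leq1$. Taking adjoints shows that $\kappa$ is symmetric.

\begin{lemma}\label{code}
Fix $\theta>0$ and a positive integer $\ell$. There is a constant $K$ such that, for large $m$ and $b=\lceil(K\log m)^{1/3}\rceil$, one can compute in time polynomial in $m$ a list of $\ell^2m$ tensors $t_e\in\{\pm1\}^{b\times b\times b}$ with
$$\kappa_0(t_e)\leq\theta b^2\quad\text{for all }e,\qquad\kappa(t_e,t_{e'})\leq\theta b^2\quad\text{for all }e\neq e'.$$
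\end{lemma}

\begin{proof}
The unit ball of a norm on $\mathbb R^p$ has a $\frac16$-net of size at most $13^p$. The maximum modulus of a trilinear form on three unit balls is at most twice its maximum modulus on such nets.

Let $t'$ be a uniformly random sign tensor. Hoeffding's inequality gives $\Pr(|\langle t',v\rangle|>u)\leq4e^{-u^2/(4\|v\|^2)}$ for every complex tensor $v$. For $G,X,Y$ as above, expanding along the rows of $X$ and $Y$ gives $\|(G\ot X\ot Y)t\|\leq\|(I\ot X\ot Y)t\|\leq\sigma(t)$. So for fixed $t$,
\begin{equation}\label{tails}
\Pr(\sigma(t')>u)\leq4\cdot13^{6b}e^{-u^2/16},\qquad
\Pr(\kappa(t,t')>u)\leq4\cdot13^{6b^2}e^{-u^2/(16\sigma(t)^2)} .
\end{equation}
Thus for independent random $t,t'$ we have $\E\,\sigma(t)=O(\sqrt b)$ and $\E\,\kappa(t,t')=O(b^{3/2})$.

Next, $\E\,\kappa_0(t)\leq4\,\E\,\kappa(t,t')$ by the standard decoupling argument \cite[\S6.1]{Ver}, which we recall. Put $Z=G\ot X\ot Y$ and let $S$ be a uniformly random set of indices. Then
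$$\langle t,Zt\rangle-\tr Z=\sum_{i\neq j}Z_{ij}t_it_j=4\,\E_S\sum_{i\in S,\,j\notin S}Z_{ij}t_it_j .$$
For fixed $S$, the last sum has the same law, jointly in $Z$, as $\sum_{i\in S,\,j\notin S}Z_{ij}t'_it_j$. This is a conditional expectation of $\langle t',Zt\rangle$, so Jensen's inequality gives the claim.

By Markov's inequality there is an absolute constant $C$ such that, for large $b$, at least half of all sign tensors $t'$ satisfy
\begin{equation}\label{good1}
\sigma(t')\leq C\sqrt b,\qquad\kappa_0(t')\leq\theta b^2/2 .
\end{equation}
Suppose that fewer than $\ell^2m$ tensors $t_e$ have been chosen, each with $\sigma(t_e)\leq2C\sqrt b$. By \eqref{tails}, the condition
\begin{equation}\label{good2}
\kappa(t_e,t')\leq\theta b^2/2\quad\text{for every chosen }t_e
\end{equation}
fails with probability at most $4\ell^2m\,13^{6b^2}e^{-\theta^2b^3/(256C^2)}$. For a suitable $K$ and large $m$ this is less than $1/2$. So some $t'$ satisfies both \eqref{good1} and \eqref{good2}.

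The points of our unit balls with entries in $\frac1{100b}\mathbb Z[i]$ form $\frac16$-nets, and they can be listed in time $b^{O(b^2)}=m^{o(1)}$. Run through the $2^{b^3}=m^{O(1)}$ sign tensors. Accept the first one that satisfies \eqref{good1} and \eqref{good2} when the maxima are taken over these nets. We have just seen that there is one. Its true maxima are at most twice as large, so the induction continues.
\end{proof}

\begin{lemma}\label{construct}
Fix $\eta>0$. Given a large $m$, one can compute in polynomial time an integer $n\leq m$ with $n/m\to1$, and a tensor $T\in\BC^n\ot\BC^n\ot\BC^n$ with bounded integer entries, a multiple of which is $\eta$-mixing.
\end{lemma}

\begin{proof}
For every $q$, the Margulis--Gabber--Galil graph is an explicit $8$-regular multigraph on $N=q^2$ vertices whose nontrivial eigenvalues have modulus at most $5\sqrt2$ \cite[\S8]{HLW}. A fixed power of it is an $\ell$-regular multigraph whose normalized adjacency matrix $M$ has norm at most $\eta/4$ on functions of mean zero. Here $\ell$ depends only on $\eta$.

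Apply Lemma \ref{code} with $\theta=\eta/(2\ell^2)$. Put $q=\lfloor\sqrt{m/b}\rfloor$ and $n=Nb$. List the neighbours of each vertex $x$, with multiplicity, as $x_1,\dots,x_\ell$. Give each triple $e=(x,i,j)$ its own block $t_e$, and write $(x_e,y_e,z_e)=(x,x_i,x_j)$. Let $T\in(\BC^N\ot\BC^b)^{\ot3}$ be the sum of the $t_e$, with $t_e$ placed in block position $(x_e,y_e,z_e)$. Its entries have modulus at most $\ell^2$.

Let $\|G\|,\|X\|_2,\|Y\|_2\leq1$, and divide these matrices into $b\times b$ blocks. Each block of $G$ has operator norm at most $1$. Put $g(x)=\tr G_{xx}$, $f(x)=\tr X_{xx}$ and $h(x)=\tr Y_{xx}$. Expanding over pairs $e,e'$ and using Lemma \ref{code},
$$\Big|\langle T,(G\ot X\ot Y)T\rangle-\ell^2\sum_xg(x)\,Mf(x)\,Mh(x)\Big|
\leq\theta b^2\sum_{e,e'}\|X_{y_ey_{e'}}\|_2\|Y_{z_ez_{e'}}\|_2\leq\theta b^2\ell^4 .$$
The last step is Cauchy--Schwarz, since each vertex occurs $\ell^2$ times as $y_e$ and $\ell^2$ times as $z_e$.

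We have $|g(x)|\leq b$ and $\|f\|_2,\|h\|_2\leq\sqrt b$. So replacing $Mf$ and $Mh$ by their means $\tr X/N$ and $\tr Y/N$ changes the sum over $x$ by at most $\eta b^2/2$. Dividing by $\ell^2b^2$ shows that $T/(\ell b)$ is $\eta$-mixing.
\end{proof}

\section{Outline of the proof}

A decomposition of length $2n+w$ will give us an $n\times n$ matrix of cubic forms that has rank at most $2w$ everywhere. Expansion forces this matrix to have large rank if its factors are well conditioned. They need not be, so we rescale them and pay for this with two small errors, one in rank and one in norm.

\medskip
\noindent\textbf{Set up.} Put $L=3\cdot10^4$ and let $\alpha>0$ be small. A tuple $P=(P_1,\dots,P_n)$ of $n\times n$ matrices is \emph{balanced} if
$$\sum_sP_s^*P_s\leq I,\qquad\sum_sP_sP_s^*\leq LI,\qquad\big(\tr P_sP_t^*\big)_{s,t}\leq\alpha nI .$$
Given tuples $Q,T,P$ and $z_1,z_2,z_3\in\BC^n$, write $\bQ=\big(Q(z_1)\ \,Q(z_2)\ \,Q(z_3)\big)$ and
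$$\bK=\begin{pmatrix}0&-T(z_3)&T(z_2)\\T(z_3)&0&-T(z_1)\\-T(z_2)&T(z_1)&0\end{pmatrix},\qquad
\bP=\begin{pmatrix}P(z_1)\\P(z_2)\\P(z_3)\end{pmatrix}.$$
The matrix $\bK$ is the $p=1$ Koszul flattening of three slices of $T$. We set
$$\Delta=\bQ\bK\bP=\sum_{\pi\in S_3}\sgn(\pi)\,Q(z_{\pi1})T(z_{\pi2})P(z_{\pi3}).$$
An $n\times n$ matrix written next to $\bQ$, $\bK$ or $\bP$ acts block by block. The following three lemmas are proved in \S\ref{koszul}.

\begin{lemma}\label{normal}
Let $n>2/\alpha$, $d\leq n$ and $w\geq0$. Suppose that some $\lambda_0$-expander in $\BC^d\ot\BC^n\ot\BC^n$ has border rank at most $2n+w$. Then there are $n$-tuples $T,P,Q$ of $n\times n$ matrices and Hermitian matrices $D,D'\geq I$ with the following properties.
\begin{enumerate}
\item $T$ is a $\lambda$-expander, where $\lambda=2\lambda_0+\frac2\alpha(2\lambda_0+\frac1n)$.
\item $P$ and $Q^\tp$ are balanced, and $\sum_sP_s^*P_s=\sum_sQ_sQ_s^*=I$.
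\item The matrix $\rho=\sum_sP_sP_s^*$ acts as the scalar $L$ on $W=\im(D-I)$. Likewise $\rho'=\sum_sQ_s^*Q_s$ acts as $L$ on $W'=\im(D'-I)$.
\item $\rank(\bQ D'\bK D\bP)\leq2w$ for all $z_1,z_2,z_3$.
\end{enumerate}
\end{lemma}

In the next two lemmas the data are those of Lemma \ref{normal}, and $z_1,z_2,z_3$ are independent standard complex Gaussian vectors. The symbol $o(1)$ denotes a quantity that tends to zero as $(\alpha,\lambda)\to(0,0)$, uniformly in $n$ and in the data.

\begin{lemma}\label{moments}
$\E\|\Delta\|_2^2=(6+o(1))n$ and $\E\|\Delta\|_4^4\leq\big(2\cdot6^4(L+1)+o(1)\big)n$.
\end{lemma}

\begin{lemma}\label{correct}
One can write $\Delta=\Delta_0+F$, where
$$\E\rank\Delta_0\leq2w+\frac{144\,n}{L^2},\qquad\E\|F\|_2^2\leq\Big(\frac{11700}{L}+o(1)\Big)n .$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thin}]
Let $w=\max(0,\ur(T)-2n)$ and apply the three lemmas. Let $\Pi_0$ be the orthogonal projection onto the image of $\Delta_0$. Then
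$$\|\Delta\|_2^2=\tr(\Pi_0\Delta\Delta^*)+\|(I-\Pi_0)F\|_2^2\leq(\rank\Delta_0)^{1/2}\|\Delta\|_4^2+\|F\|_2^2 .$$
Take expectations and apply Cauchy--Schwarz. Since $11700/L=0.39$, we get
$$\E\rank\Delta_0\geq\Big(\frac{5.61^2}{2\cdot6^4\cdot30001}-o(1)\Big)n .$$
The fraction exceeds $4.04\cdot10^{-7}$. Choose first $\alpha$ and then $\lambda_0<\alpha/2$ so small that the right side is at least $4\cdot10^{-7}n$ whenever $n\geq1/\lambda_0$. As $144/L^2=1.6\cdot10^{-7}$, we obtain $w\geq1.2\cdot10^{-7}n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $n$ and $T$ from Lemma \ref{construct} with $\eta=10^{-8}\lambda_0$, and let $d=\lceil10^{-8}n\rceil$. By Lemma \ref{restrict}, any $d$ orthonormal vectors give slices of $T$ that form a multiple of a $\lambda_0$-expander. Proposition \ref{subst} and Theorem \ref{thin} give
$$\max(n,\ur(T))\geq n-d+(2+1.2\cdot10^{-7})n\geq(3+1.1\cdot10^{-7})n-1 .$$
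Pad $T$ with zeros to obtain $T_m$. Since $n/m\to1$, the theorem follows.
\end{proof}

\section{Scaled Koszul flattenings}\label{koszul}

We prove Lemma \ref{normal} in \S\ref{s1}. After some general estimates in \S\ref{s2}, we prove Lemma \ref{moments} in \S\ref{s3} and Lemma \ref{correct} in \S\ref{s4}.

\subsection{The normal form}\label{s1}
Append zero slices so that $d=n$. After a small perturbation we have a $2\lambda_0$-expander
$$T^0(z)=\sum_{i\in\mathcal I\sqcup\mathcal J\sqcup\mathcal R}(a_i^\tp z)\,c_ib_i^\tp,\qquad|\mathcal I|=|\mathcal J|=n,\quad|\mathcal R|=w,$$
in which each of $(a_i)_{i\in\mathcal I}$, $(c_i)_{i\in\mathcal I}$, $(a_j)_{j\in\mathcal J}$, $(b_j)_{j\in\mathcal J}$ is a basis. Let $B$ have rows $b_j^\tp$, $j\in\mathcal J$, and let $C$ have columns $c_i$, $i\in\mathcal I$. Define
$$P^0(z)=B^{-1}\diag(a_j^\tp z)_{j\in\mathcal J},\qquad Q^0(z)=\diag(a_i^\tp z)_{i\in\mathcal I}\,C^{-1}.$$
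Write $T^0=T_{\mathcal I}+T_{\mathcal J}+T_{\mathcal R}$. Both $T_{\mathcal J}(z)P^0(z')$ and $Q^0(z)T_{\mathcal I}(z')$ are symmetric in $z,z'$. So $T_{\mathcal I}$ and $T_{\mathcal J}$ contribute nothing to the alternating sum $\bQ^0\bK^0\bP^0$. Each term of $T_{\mathcal R}$ contributes to $\bK^0$ the Kronecker product of a skew-symmetric $3\times3$ matrix with a rank one matrix. Hence
\begin{equation}\label{lowrank}
\rank(\bQ^0\bK^0\bP^0)\leq2w\quad\text{for all }z_1,z_2,z_3 .
\end{equation}

For positive definite $G,H$ put $N(G,H)=\sum_{s,t}G_{st}(P^0_s)^*HP^0_t$. This is the entrywise product of $(a_j^*Ga_k)_{j,k\in\mathcal J}$ and $(B^{-1})^*HB^{-1}$. By Oppenheim's inequality \cite[\S7.8]{HJ}, the determinant of an entrywise product of positive definite matrices is at least the product of their determinants. So $\det N(G,H)\geq c\det G\det H$ for a constant $c>0$. Define $N'(G,H')$ in the same way from $(Q^0)^\tp$; it satisfies a bound of the same form. On the domain $0<G,H,H'\leq I$ consider
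$$f=\log\det N(G,H)+\log\det N'(G,H')-\alpha n\log\det G-L\log\det H-L\log\det H' .$$
Since $\alpha n>2$ and $L>1$, the function $f$ tends to $+\infty$ when any of $G,H,H'$ approaches a singular matrix. It therefore has a minimum. Fix a minimizer and set
\begin{gather*}
T_s=\sum_t(G^{1/2})_{st}T^0_t,\qquad P_s=H^{1/2}\sum_t(G^{1/2})_{st}P^0_t\,N^{-1/2},\qquad D=H^{-1/2},\\
Q_s^\tp=(H')^{1/2}\sum_t(G^{1/2})_{st}(Q^0_t)^\tp(N')^{-1/2},\qquad D'=\big((H')^{-1/2}\big)^\tp .
\end{gather*}
Then $\sum_sP_s^*P_s=\sum_sQ_sQ_s^*=I$, and (4) follows from \eqref{lowrank}.

Replace $H$ by $H^{1/2}(I+\tau X)H^{1/2}$ with $X$ Hermitian. The derivative of $f$ at $\tau=0$ is $\tr\big(X(\rho-LI)\big)$. It is nonnegative whenever small $\tau>0$ stay in the domain. This is so for every $X\leq0$, which gives $\rho\leq LI$. It is also so for the orthogonal projection onto $\im(I-H)=W$. Together with $\rho\leq LI$, this forces $\rho=L$ on $W$. The same argument for $H'$ completes (3).

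Vary $G$ in the same way. The derivative is $\tr\big(X(\Gamma-\alpha nI)\big)$, where
$$\Gamma=\big(\tr P_sP_t^*\big)_{s,t}+\big(\tr Q_sQ_t^*\big)_{s,t}$$
is a sum of two positive semidefinite matrices, each of trace $n$. As before, $\Gamma\leq\alpha nI$, which completes (2), and $\Gamma=\alpha n$ on $\im(I-G)$. Hence $\rank(I-G)\leq2/\alpha$.

It follows that $\sum_sT^0_sX(T^0_s)^*-\sum_sT_sXT_s^*$ is a sum of at most $2/\alpha$ terms $T^0(v)XT^0(v)^*$ with $\|v\|\leq1$. By \eqref{slice}, each has $2$-norm at most $(2\lambda_0+1/n)\|X\|_2$. This proves (1). \qed

\subsection{Estimates for balanced tuples}\label{s2}
From now on $\Phi$ is the map attached to the tuple $T$ of Lemma \ref{normal}. Properties (1)--(4) are preserved on replacing $(Q,T,P)$ by $(P^\tp,T^\tp,Q^\tp)$ and $(D,D')$ by $(D'^\tp,D^\tp)$. So each estimate below has a transposed version.

For a standard complex Gaussian vector $z$ and matrices $Z_{st}$, Wick's formula gives
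\begin{equation}\label{wick}
\E\Big\|\sum_{s,t}z_s\bar z_tZ_{st}\Big\|_2^2=\sum_{s,t}\|Z_{st}\|_2^2+\Big\|\sum_sZ_{ss}\Big\|_2^2 .
\end{equation}
If $\sum_sQ_sQ_s^*\leq I$, then the block row $(Q_1\cdots Q_n)$ is a contraction, so
\begin{equation}\label{row}
\Big\|\sum_sQ_sZ_s\Big\|_2^2\leq\sum_s\|Z_s\|_2^2 .
\end{equation}

Let $U$ be any balanced tuple. Then so is $\Pi U$, for every orthogonal projection $\Pi$. The sums $\sum_{s,t}\|U_sU_t^*\|_2^2$, $\sum_{s,t}\|U_s^*U_t\|_2^2$ and $\sum_{s,t}|\tr U_sU_t^*|^2$ are the traces of the squares of the three matrices in the definition of balanced. Each of those matrices has trace at most $n$. Hence
\begin{equation}\label{three}
\sum_{s,t}\|U_sU_t^*\|_2^2\leq n,\qquad\sum_{s,t}\|U_s^*U_t\|_2^2\leq Ln,\qquad\sum_{s,t}|\tr U_sU_t^*|^2\leq\alpha n^2 .
\end{equation}
With \eqref{mix} this gives
\begin{equation}\label{small}
\sum_{s,t}\|\Phi(U_sU_t^*)\|_2^2\leq(\sqrt\alpha+\lambda)^2n .
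\end{equation}

\begin{lemma}\label{exchange}
If $U$ and $V$ are balanced, then $\sum_s\big\|\sum_tT_tU_sV_t^*\big\|_2^2\leq\sqrt L\,(\sqrt\alpha+\lambda)n$.
\end{lemma}

\begin{proof}
The left side equals $\sum_{t,u}\tr(V_t^*V_uZ_{tu})$, where $Z_{tu}=\sum_sU_s^*T_u^*T_tU_s$. Moreover
$$\sum_{t,u}\|Z_{tu}\|_2^2=\sum_{s,s',t,u}\tr\big(T_tU_sU_{s'}^*T_t^*\,T_uU_{s'}U_s^*T_u^*\big)=\sum_{s,s'}\|\Phi(U_sU_{s'}^*)\|_2^2 .$$
Apply Cauchy--Schwarz, \eqref{three} and \eqref{small}.
\end{proof}

\subsection{Second and fourth moments}\label{s3}
Put $M_{stu}=Q_sT_tP_u$. Then $\E\|\Delta\|_2^2=6\sum_\pi\sgn(\pi)c_\pi$, where
$$c_\pi=\sum_{s,t,u}\tr\big(M_{stu}M_{\pi(stu)}^*\big)$$
and $\pi$ permutes the three indices. Since $\rho,\rho'\leq LI$ have trace $n$, \eqref{mix} gives
\begin{equation}\label{cid}
c_{\mathrm{id}}=\tr(\rho'\Phi(\rho))=(1+o(1))n .
\end{equation}

Let $X_s=\sum_tT_tP_sP_t^*$ and $Y_s=\sum_tQ_t^*Q_sT_t$. By Lemma \ref{exchange} and its transposed version, $\sum_s\|X_s\|_2^2$ and $\sum_s\|Y_s\|_2^2$ are $o(1)n$. The other terms are as follows.
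$$\begin{array}{c|cccc}
\pi(stu)&uts&sut&tsu&tus\\\hline
c_\pi&\sum_{s,u}\tr\big(Q_u^*Q_s\Phi(P_uP_s^*)\big)&\sum_u\tr(\rho'X_uT_u^*)&\sum_s\tr(Y_s\rho T_s^*)&\sum_s\tr(Y_sX_s^*)
\end{array}$$
The remaining $3$-cycle gives the conjugate of the last entry. All five terms are $o(1)n$ by Cauchy--Schwarz. For the first we use \eqref{small} and $\sum_{s,u}\|Q_u^*Q_s\|_2^2=n$. For the second and third we use $\sum_s\|T_s\|_2^2=\tr\Phi(I)\leq(1+\lambda)n$. Thus $\E\|\Delta\|_2^2=(6+o(1))n$.

For the fourth moment write $q=Q(z_1)$ and $p=P(z_3)$. By \eqref{wick} and \eqref{three},
$$\E\|p\|_4^4\leq(L+1)n,\qquad\E\|q\|_4^4\leq(L+1)n,\qquad\E\|p\|_2^4\leq(1+\alpha)n^2 .$$
Applying \eqref{wick} in the variable $z_2$, with $\Phi^*$ the adjoint of $\Phi$, gives
\begin{equation}\label{four}
\E\|qT(z_2)p\|_4^4=\E\|q\,\Phi(pp^*)q^*\|_2^2+\E\|p^*\Phi^*(q^*q)\,p\|_2^2 .
\end{equation}
Write $\Phi(pp^*)=\frac1n\|p\|_2^2I+Z$. Then $Z$ is independent of $q$, and $\|Z\|_2\leq\lambda\|p\|_4^2$. By \eqref{wick} and \eqref{row},
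$$\E\|qZq^*\|_2^2\leq(L^2+L)\,\E\|Z\|_2^2=o(1)n .$$
The scalar part contributes $n^{-2}\,\E\|p\|_2^4\,\E\|q\|_4^4\leq(1+\alpha)(L+1)n$. By the triangle inequality, the first term of \eqref{four} is at most $(L+1+o(1))n$. By transposition, so is the second. The six summands of $\Delta$ have the same law up to sign, so Minkowski's inequality completes the proof of Lemma \ref{moments}. \qed

\subsection{Removing the scaling matrices}\label{s4}
We have no upper bound on $D$. The point is that $\bP$ maps almost onto $W^3$, so that $D$ can be cancelled by a bounded change of the source.

Let $\Pi$ and $\Pi'$ be the orthogonal projections onto $W^\perp$ and $W'^\perp$. By (3) they commute with $\rho$ and $\rho'$ respectively. Put $U=\Pi P$ and $V=(I-\Pi)P$. Let $\bV=(I-\Pi)\bP$, viewed as a map to $W^3$, so that $D\bP=D\bV+\Pi\bP$.

By (3), the operator $S=\bV\bV^*$ on $W^3$ has mean $LI$. Summing over its nine blocks and using \eqref{wick} and \eqref{three},
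$$\E\|S-LI\|_2^2=9\sum_{s,t}\|V_sV_t^*\|_2^2\leq9n .$$
Let $\Lambda$ be the spectral projection of $S$ for the interval $[L/2,3L/2]$, and let $\nu$ be its corank in $W^3$. Then $\E\nu\leq36n/L^2$. With $S^{-1}$ taken on $\im\Lambda$, define
$$Y=S^{-1}\Lambda(I-D^{-1})\Lambda\bV,\qquad E=\bV^*Y .$$
We have $0\leq I-D^{-1}\leq I$, $\|\Lambda\bV\|^2\leq3L/2$ and $\|\bV^*S^{-1}\Lambda\|^2\leq2/L$. Therefore
$$\|Y\|^2\leq6/L,\qquad\|E\|^2\leq3 .$$

The matrix $\bV E=\Lambda(I-D^{-1})\Lambda\bV$ differs from $(I-D^{-1})\bV$ by rank at most $2\nu$. Hence $D\bV(I-E)$ differs from $\bV$ by rank at most $2\nu$, and
$$\rank\big(D\bP(I-E)-(\bP-\Pi\bP E)\big)\leq2\nu .$$
The transposed construction gives $E'$ and $\nu'$, obeying the same bounds, with
$$\rank\big((I-E')\bQ D'-(\bQ-E'\bQ\Pi')\big)\leq2\nu' .$$
Put $\Delta_0=(\bQ-E'\bQ\Pi')\bK(\bP-\Pi\bP E)$. By (4), $\rank\Delta_0\leq2w+2\nu+2\nu'$, which gives the first assertion of Lemma \ref{correct}. It remains to bound
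\begin{equation}\label{F}
F=\Delta-\Delta_0=\bQ\bK\Pi\bP E+E'\bQ\Pi'\bK\bP-E'\bQ\Pi'\bK\Pi\bP E .
\end{equation}

Let $\tilde Q$ be either $Q$ or $Q\Pi'$. The matrix $\tilde\bQ\bK\Pi\bP\bV^*$ consists of three blocks, indexed by $e\in\{1,2,3\}$. Each block is a signed sum of the six products
$$\tilde Q(z_a)T(z_b)U(z_c)V(z_e)^*,\qquad\{a,b,c\}=\{1,2,3\}.$$
By \eqref{wick}, the expected squared $2$-norm of such a product is a sum of two terms. The first is
$$\sum_{s,t,u,v}\|\tilde Q_sT_tU_uV_v^*\|_2^2=\tr\Big(\sum_s\tilde Q_s^*\tilde Q_s\,\Phi(\Omega)\Big),\qquad\Omega=\sum_{u,v}U_uV_v^*V_vU_u^* .$$
Since $0\leq\Omega\leq\Pi\rho\Pi\leq\rho$ and $\sum_s\tilde Q_s^*\tilde Q_s\leq\rho'$, it is at most $(1+o(1))n$ by \eqref{cid}. The second term depends on $e$.
\begin{itemize}
\item If $e=c$, it vanishes, because $\sum_uU_uV_u^*=\Pi\rho(I-\Pi)=0$.
\item If $e=b$, it equals $\sum_{s,u}\|\tilde Q_s\sum_tT_tU_uV_t^*\|_2^2$. This is $o(1)n$ by $\rho'\leq LI$ and Lemma \ref{exchange}.
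\item If $e=a$, it equals $\sum_{t,u}\|\sum_s\tilde Q_sT_tU_uV_s^*\|_2^2$. By \eqref{row} this is at most $\tr\Phi(\Omega)\leq\tr\Phi(\rho)=(1+o(1))n$.
\end{itemize}
In each block, two of the six products have $e=a$. Minkowski's inequality now gives
$$\E\|\tilde\bQ\bK\Pi\bP E\|_2^2\leq\frac6L\,\E\|\tilde\bQ\bK\Pi\bP\bV^*\|_2^2\leq\Big(\frac{18(4+2\sqrt2)^2}{L}+o(1)\Big)n .$$
This bounds the first term of \eqref{F} and, by transposition, the second. It bounds the third up to the factor $\|E'\|^2\leq3$. Since $18(4+2\sqrt2)^2(2+\sqrt3)^2<11700$, Lemma \ref{correct} follows. \qed

\section{Proof of Theorem \ref{rankthm}}

We attach three small tensors to an expander. Two of them force a short decomposition to produce a partial endomorphism of the expander. The third serves for substitution, as in \cite{AFT}.

We may assume that $\epsilon<1$. Put $\lambda=\epsilon/4$ and $k=\lceil\sqrt m\rceil$. Apply Lemma \ref{construct} to $m-k-1$ with $\eta=\lambda^2$, and let $X$ consist of the first $d=\lceil\lambda n\rceil$ slices of the resulting tensor. By Lemma \ref{restrict}, a multiple of $X$ is a $\lambda$-expander. Index the coordinates of $\BC^n$ by a subset of $\{1,\dots,k\}^2$.

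Consider trilinear forms in the three arguments
$$(a,z,u)\in\BC^d\oplus\BC^k\oplus\BC^{m-d-k},\qquad(b,y,t)\in\BC^n\oplus\BC^k\oplus\BC,\qquad(c,x)\in\BC^n\oplus\BC^k .$$
Add unused coordinates so that each argument lies in $\BC^m$, and let $v_1,\dots,v_m$ be the coordinates of the third. Define
$$S'=c^\tp X(a)b+\sum_{p,q}z_p\,b_{pq}\,x_q+\sum_{p,q}z_p\,y_q\,c_{pq},\qquad S_m=S'+t\sum_{j=1}^{m-d-k}u_jv_j .$$
In any decomposition of $S_m$, the first factors span the linear forms in $u$ when restricted to $a=z=0$. So we can kill $m-d-k$ terms by making $u$ a linear function of $(a,z)$. Setting $t=0$ then gives
\begin{equation}\label{rsub}
\bR(S_m)\geq m-d-k+\bR(S').
\end{equation}

Write $S'=\sum_{i=1}^rf_i(a,z)\,g_i(b,y)\,h_i(c,x)$ with $r=\bR(S')$. Omitted arguments below are zero. Let $\mathcal S$ be the set of $i$ for which the form $f_i(z)$ is nonzero. Choose general $z^0,z^1\in\BC^k$. For $i\in\mathcal S$ we then have $f_i(z^0)\neq0$, and two of the ratios $\mu_i=f_i(z^1)/f_i(z^0)$ agree only if the corresponding forms $f_i(z)$ are proportional. Comparing coefficients,
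\begin{equation}\label{gadget}
\sum_{i\in\mathcal S}f_i(z)g_i(b)h_i(x)=\sum_{p,q}z_pb_{pq}x_q,\qquad\sum_{i\in\mathcal S}f_i(z)g_i(b)h_i(c)=0 .
\end{equation}

By the first identity, $b\mapsto(g_i(b))_{i\in\mathcal S}$ is injective. Symmetrically, so is $c\mapsto(h_i(c))_{i\in\mathcal S}$. Call their images $B,C\subset\BC^{\mathcal S}$, and let $\mu=\diag(\mu_i)$. By the second identity, $B$ and $\mu B$ are both orthogonal to $C$ under the nondegenerate diagonal bilinear form with entries $f_i(z^0)$. Hence $\dim(B+\mu B)\leq|\mathcal S|-n$, and the space
$$\Gamma=\{(b,b'):\ g_i(b')=\mu_ig_i(b)\text{ for }i\in\mathcal S,\ \ g_i(b)=0\text{ for }i\notin\mathcal S\}$$
has dimension
$$e\geq2n-(|\mathcal S|-n)-(r-|\mathcal S|)=3n-r .$$
Define $\Gamma'$ likewise from the $h_i$. It has dimension $e'\geq3n-r$. For $(b,b')\in\Gamma$ and $(c,c')\in\Gamma'$ we have $g_i(b')h_i(c)=g_i(b)h_i(c')$ for every $i$. Therefore
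\begin{equation}\label{endo}
c^\tp X_sb'=c'^\tp X_sb\quad\text{for all }s .
\end{equation}

We claim that, for $(\xi,\xi')\neq0$, the map $(b,b')\mapsto\xi b+\xi'b'$ on $\Gamma$ has kernel of dimension at most $k$. If $\xi'=0$, then $b=0$ forces $b'=0$. Otherwise $b'$ is a fixed multiple of $b$ on the kernel, so $(g_i(b))_{i\in\mathcal S}$ is supported on a fixed level set of $\mu$. The first identity of \eqref{gadget} then shows that $\sum_{p,q}z_pb_{pq}x_q$ is divisible by a fixed nonzero linear form in $z$. This confines $b$ to a space of dimension at most $k$, proving the claim.

Suppose that $3n-r>2k$. The group $SL_2(\BC)$ acts on $\BC^2\ot\BC^n$, and acting on $\Gamma$ and $\Gamma'$ simultaneously preserves \eqref{endo}. Fix a basis of $\Gamma$, and consider the Gram determinant of its image under $\gamma\in SL_2(\BC)$. Let $\gamma^*\gamma$ have eigenvalues $\tau\geq\tau^{-1}$. By the claim and compactness of the unit sphere of $\BC^2$, this determinant is at least a positive constant times $\tau^{e-k}\tau^{-k}$. As $e>2k$, it attains a minimum, and we apply a minimizing $\gamma$ to both spaces.

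Let the columns of $\binom{P_1}{P_2}$ be an orthonormal basis of $\Gamma$, and let the rows of $(Q_1\ Q_2)$ be one of $\Gamma'$. The first order condition at the minimum is $\tr P_iP_j^*=\delta_{ij}e/2$. Also $\sum_{i,j}\|P_iP_j^*\|_2^2=e$ and $\sum_{i,j}\|Q_i^*Q_j\|_2^2=e'$. Rescale $X$ to a $\lambda$-expander. Expanding the square and using \eqref{endo} and \eqref{mix},
$$0=\sum_s\|Q_1X_sP_2-Q_2X_sP_1\|_2^2\geq\frac{ee'}{2n}-\lambda\sqrt{ee'} .$$
Thus $3n-r\leq\sqrt{ee'}\leq2\lambda n$.

In all cases $r\geq3n-\max(2k,2\lambda n)$. By \eqref{rsub}, $\bR(S_m)\geq(4-3\lambda)m-o(m)$, which is at least $(4-\epsilon)m$ for large $m$. \qed

\end{document}
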